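# Smoothing symmetric powers of del Pezzo surfaces: an infinite series beginning with the cubic fourfold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every symmetric power of every del Pezzo surface has unobstructed deformations and deforms to a smooth Fano manifold. We compute all Hodge numbers of these manifolds. For the projective plane we obtain, in every even dimension 2n ≥ 4, a Fano manifold of Picard number one and index three. Its fourth cohomology is of K3 type, and its period map is generically a local isomorphism onto a 20-dimensional domain. The first two members are the cubic fourfold and the Peskine sixfold. Over ℚ, the periods are those of polarized hyperkähler fourfolds of degree 16n − 26.

## Introduction

De Biase, Fatighenti and Tanturri [DFT] described all Fano threefolds as zero loci in products of (weighted) Grassmannians, as a test for a search in higher dimension. One stated goal of that search is to find Fano manifolds of K3 type in any dimension, because of their links with hyperkähler geometry.

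**Previous results.** The model example is the cubic fourfold. It has 20 moduli and the periods of a hyperkähler fourfold of Beauville–Bogomolov degree 6 [BD]. The Peskine sixfold is related in the same way to the Debarre–Voisin fourfolds, of degree 22 [DV, BFM, BS]. Searches among zero loci have produced further examples, but only a short list with Picard number one [Fa, BFMT].

Flapan, Macrì, O'Grady and Saccà [FMOS] constructed Fano manifolds of index three in every dimension divisible by four. These are fixed components of antisymplectic involutions, and they smooth Uhlenbeck spaces of rank two sheaves on ℙ². The first is the cubic fourfold. Zuliani [Zu] computed the Hodge numbers of the second, and showed that it has Picard number one and is of K3 type.

To my knowledge, no series of Fano manifolds of Picard number one and unbounded dimension was known to carry a locally complete variation of Hodge structure of K3 type. We construct one.

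**New results.** We work over ℂ. Let S be a smooth del Pezzo surface of degree d and Picard number ρ = 10 − d. Let n ≥ 2 and $Y=\mathrm{Sym}^nS$. Write Θ for tangent sheaves and $\mathbb T^1(Y)$ for the space of first-order deformations of Y.

**Theorem A.** *The deformations of Y are unobstructed, and there is an exact sequence*
$$0\to H^1(S,\Theta_S)\to \mathbb T^1(Y)\to H^0(S,K_S^{-2})\to 0 .$$
*Let $\mathcal X\to\Delta$ be a deformation over a disc whose first-order class maps to a section f with smooth zero divisor. Then $X_t$ is a smooth Fano manifold for small t ≠ 0.*

*These manifolds form one deformation family $X_n(S)$. They have dimension 2n, Picard number ρ, and*
$$(-K)^{2n}=(2n-1)!!\,d^n,\qquad h^0(-K)=\tbinom{n+d}{n},\qquad h^0(\Theta)=0,\qquad h^1(\Theta)=d+11 .$$

Such an f always exists, since $|-2K_S|$ is base point free. Let $\widetilde S\to S$ be the K3 double cover branched along f = 0. Let $N\subset H^2(\widetilde S,\mathbb Q)$ be the anti-invariant part. Put $H_k=H^*(S,\mathbb Q)$ for odd k, and $H_k=N$, placed in degree 2, for even k.

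**Theorem B.** *The limit Hodge structure of $X_t$ is pure, and*
$$H^*_{\lim}\cong\bigoplus_{\lambda\vdash n}\Big(\bigotimes_k \mathrm{Sym}^{m_k}H_k\Big)[-2(n-\ell)]\,(-(n-\ell)),$$
*where λ has ℓ parts, of which $m_k$ equal k. Thus $\sum h^{p,q}(X_n(S))x^py^q$ is the coefficient of $z^n$ in $\prod_{k\ge1}\Phi_k^{-1}$, where*
$$\Phi_k=\begin{cases}(1-x^{k-1}y^{k-1}z^k)(1-x^ky^kz^k)^{\rho}(1-x^{k+1}y^{k+1}z^k),&k\text{ odd},\\ (1-x^{k+1}y^{k-1}z^k)(1-x^ky^kz^k)^{20-\rho}(1-x^{k-1}y^{k+1}z^k),&k\text{ even}.\end{cases}$$

**Theorem C.** *Let X belong to the family $X_n=X_n(\mathbb P^2)$.*

1. *We have $\mathrm{Pic}\,X=\mathbb Zh$, $-K_X=3h$ and $h^{2n}=(2n-1)!!$. The family $X_2$ is the deformation family of cubic fourfolds, and $X_3$ is that of Peskine sixfolds.*
2. *Put $q(a,b)=\frac1{(2n-5)!!}\int_X a\,b\,h^{2n-4}$ on $H^4(X,\mathbb Q)$, with $(-1)!!=1$. Let $H^4_{\rm var}$ be the orthogonal complement of $h^2$ and $c_2(X)$. Its nonzero Hodge numbers are $(h^{3,1},h^{2,2},h^{1,3})=(1,20,1)$, and*
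$$(H^4_{\rm var},-q)\cong\big(U^2\oplus E_8(-1)^2\oplus\langle-2\rangle\oplus\langle-(16n-26)\rangle\big)\otimes\mathbb Q .$$
3. *For general X, the period map of $H^4_{\rm var}$ is a local isomorphism from the Kuranishi space of X to the 20-dimensional period domain.*
4. *For very general X, there is a hyperkähler fourfold M of $K3^{[2]}$ type, with a polarization of square 16n − 26 and divisibility 2, and a Hodge isometry $(H^4_{\rm var}(1),-q)\cong H^2(M,\mathbb Q)_{\rm prim}$.*

The degrees 6, 22, 38, … begin with those of the Beauville–Donagi, Debarre–Voisin and Iliev–Ranestad [IR] families. I know of no earlier construction of $X_n$ for n ≥ 4. For example, $X_4$ is an eightfold of degree 105. Its Hodge numbers in degrees 4, 6 and 8 are (1,22,1), (1,23,1) and (1,22,254,22,1).

Statement 4 is Hodge-theoretic. We do not construct an algebraic correspondence or a K3 category.

For n = 2 we get fourfolds of every Picard number up to 9, which is the maximum for a non-product [Ca]. Their Picard numbers and degrees are those of Secci's blow-ups of cubic fourfolds along planes [Se], and we do not claim these fourfolds as new.

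**Method.** We show that $\mathrm{Sym}^nS$ has no local obstructions, and that the deformations in Theorem A are locally determined by their first-order terms (§1). Where f ≠ 0, the local model is the Calogero–Moser space. Along f = 0 we construct a new matrix model and prove that it is smooth (§2). Nearby cycles then give the cohomology (§3) and the periods (§4).

Some precedents should be credited.

- The case of $\mathrm{Sym}^2\mathbb P^2$ is the classical degeneration to the determinantal cubic [Ha].
- Hitchin [Hi] deformed Hilbert schemes using sections of $K_S^{-1}$.
- The new matrix model was suggested by the BKP reduction of the KP hierarchy and by Wang's Hecke–Clifford algebras [Wa]. Neither theory is used in the proofs.

## 1. Deformations of symmetric powers

In this section S is any smooth surface and $Y=\mathrm{Sym}^nS$. Local statements refer to the analytic topology. Put
$$D=S\times \mathrm{Sym}^{n-2}S,\qquad \nu:D\to Y,\quad (p,z)\mapsto 2p+z .$$
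We write K for the pullback of $K_S$ to D by the first projection.

The variety Y is Gorenstein, and D is Cohen–Macaulay. The sheaves $\Theta_Y$ and $\Omega_Y^{[i]}$ consist of the invariant vector fields and invariant i-forms on $S^n$. They are maximal Cohen–Macaulay, being direct summands of finite pushforwards of vector bundles.

Functions on a symmetric power are generated by the sums $\sum g(p_i)$. Hence $D\to S\times Y$ is a closed embedding, and:

(∗) *Near $y\in Y$, the $\mathcal O_Y$-module $\nu_*\mathcal O_D$ is generated by functions on S defined near the support of y.*

Let $Z_r\subset Y$ be the set of cycles supported on fewer than n − r points. It has codimension 2r + 2 in Y, and its preimage has codimension 2r in D.

Outside $Z_1$ the singularities of Y are transversally $A_1$. Given local coordinates u, v on S, put
$$x_1=(u_1-u_2)^2,\qquad x_2=(u_1-u_2)(v_1-v_2),\qquad x_3=(v_1-v_2)^2 .$$
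The local equation of Y is $x_1x_3=x_2^2$. Intrinsically, the normal cone is the zero set of the discriminant $\mathrm{Sym}^2\Theta_S\to K_S^{-2}$.

Let $\mathcal T^i=\mathcal Ext^i(L_Y,\mathcal O_Y)$, where $L_Y$ is the cotangent complex. Outside $Z_1$ we obtain a canonical isomorphism $\mathcal T^1\cong\nu_*K^{-2}$, under which
$$\{x_1x_3-x_2^2=t\varphi\}\longleftrightarrow \varphi\cdot(\partial_u\wedge\partial_v)^2 .\tag{1}$$

**Proposition 1.1.** *On all of Y we have $\mathcal T^1\cong\nu_*K^{-2}$ and $\mathcal T^2=0$.*

*Proof.* We use Schlessinger's depth argument [Sch]. Let j be the inclusion of the complement of a closed set Z of codimension c. The local cohomology of $\mathcal O_Y$ along Z vanishes in degrees below c. So the spectral sequence with terms $R^aj_*j^*\mathcal T^b$ converges to $\mathcal T^{a+b}$ for a + b ≤ c − 2. Also, if $\mathcal G$ is Cohen–Macaulay and Z has codimension c′ in its support, then $R^aj_*j^*\mathcal G=0$ for 0 < a < c′ − 1.

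Take $Z=Z_1$. Then $R^1j_*\Theta=R^2j_*\Theta=0$, so $\mathcal T^1=j_*j^*\mathcal T^1=\nu_*K^{-2}$.

Take $Z=Z_2$. Then $R^2j_*\Theta=0$ and $R^1j_*\mathcal T^1=0$. It remains to show that $\mathcal T^2=0$ outside $Z_2$. Up to smooth factors, the singularities there are $A_1$, $A_1\times A_1$ and $\mathbb C^4/\mathfrak S_3$. The first two are complete intersections.

The ring of the third is generated by three quadrics and four cubics, so it is Gorenstein of embedding codimension three. For such a reduced ring the conormal module $I/I^2$ is maximal Cohen–Macaulay [He]. Therefore $\mathcal T^2=\mathcal Ext^1(I/I^2,\mathcal O)=0$. ∎

From now on, f is a section of $K_S^{-2}$ whose zero divisor Γ is smooth or empty. We call a deformation $\mathcal X\to\Delta$ of Y an **f-deformation** if its first-order class in $H^0(\mathcal T^1)=H^0(D,K^{-2})$ is the pullback of f.

Near any point of S there are coordinates in which
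$$f=(\partial_u\wedge\partial_v)^2\qquad\text{or}\qquad f=u\,(\partial_u\wedge\partial_v)^2 .\tag{2}$$
Indeed, a unit factor g is removed by replacing v by a function v′ with $\partial v'/\partial v=g^{-1/2}$.

**Proposition 1.2.** *Any two f-deformations of a germ (Y,y) are isomorphic over Δ, by an isomorphism that is the identity on Y.*

*Proof.* Embed the germ in affine space, with a column of equations $F_0$. Since the first-order classes agree, the two deformations have equations F and F′ that are both congruent to $F_0+tF_1$ modulo $t^2$.

A vector field on Y lifts to an ambient vector field ξ with $\xi F_0=AF_0$ for some matrix A. The Lie derivative of the first-order class along ξ is
$$\delta(\xi)=[\xi F_1-AF_1]\in\mathcal T^1_y .$$
This formula shows that δ is $\mathcal O_Y$-linear.

*The map δ is surjective.* If ξ is induced by a vector field on S, naturality gives $\delta(\xi)=L_\xi f$. In the two cases of (2), the field $\xi=a\,\partial_u$ gives the coefficients $-2a_u$ and $a-2ua_u$. Both operators are surjective on convergent power series: the second multiplies $u^iv^j$ by 1 − 2i. Now apply (∗).

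Suppose that $F'\equiv F+t^kG \pmod{t^{k+1}}$ with k ≥ 2. By flatness, G defines a class in $\mathcal T^1_y$. Choose ξ with $\delta(\xi)=[G]$. We have $\exp(t^{k-1}\xi)F_0=MF_0$ for a matrix $M\equiv1+t^{k-1}A \pmod{t^k}$. Hence
$$M^{-1}\exp(t^{k-1}\xi)F\equiv F+t^k(\xi F_1-AF_1)\pmod{t^{k+1}} .$$
The remaining difference from F′ is zero in $\mathcal T^1_y$. It can therefore be removed by changing coordinates and equations in order $t^k$.

All these changes are the identity modulo $t^{k-1}$, so their composite converges t-adically. Artin approximation [Ar], applied to coordinate changes of the form $x\mapsto x+t\,g(x,t)$, gives an analytic isomorphism. ∎

## 2. The local models

### 2.1. The Calogero–Moser model

Consider n×n matrices U, V, a column a and a row b satisfying $[U,V]+ab=s\cdot1$, modulo $GL_n$. We use the following standard facts [Wi, Na, GG].

- The quotient is flat over the s-line. Its central fibre is $\mathrm{Sym}^n\mathbb C^2$, with $\mathrm{tr}\,U^iV^j=\sum_k u_k^iv_k^j$.
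- The other fibres are isomorphic to the smooth Calogero–Moser space $C_n$.
- The family has a projective simultaneous resolution. It is an isomorphism for s ≠ 0 and is the Hilbert–Chow morphism for s = 0. It identifies $H^*(C_n)$ with $H^*(\mathrm{Hilb}^n\mathbb C^2)$.

The involution $(U,V,a,b,s)\mapsto(U^T,V^T,-b^T,a^T,-s)$ is trivial on the central fibre. So every anti-invariant function is s times an invariant one. The family is thus pulled back from a flat family $\mathcal C_n$ with parameter $t=-4s^2$.

### 2.2. A symplectic matrix model

Let (E,ω) be a symplectic vector space of dimension 2n, and let * denote the adjoint. Put
$$\mathfrak g=\{W: W^*=-W\},\qquad \mathfrak p=\{V: V^*=V\}.$$
For $a\in E$, define $P\in\mathfrak g$ by $Px=\omega(a,x)a$. Consider the equation
$$\mu(W,V,a):=[W,V]+WP+PW=s\cdot 1,\qquad (W,V,a)\in\mathfrak g\times\mathfrak p\times E.\tag{3}$$
The map μ takes values in $\mathfrak p$ and is equivariant for G = Sp(E).

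Here are explicit solutions for s ≠ 0. Take a symplectic basis indexed by ±1,…,±n. Let W be diagonal with entries $w_{-i}=-w_i$, where the numbers $u_i=w_i^2$ for i > 0 are distinct and nonzero. Choose a so that $P_{ii}=s/2w_i$. Put
$$V_{ii}=V_{-i,-i}=v_i,\qquad V_{ij}=-\frac{w_i+w_j}{w_i-w_j}P_{ij}\quad(i\ne j).\tag{4}$$

**Lemma 2.1.** *For s ≠ 0, the quotient $B_n=\mu^{-1}(s\cdot1)/\!/G$ is smooth of dimension 2n.*

*Proof.* Put R = V + P. Then $\mu=WR-R^*W$, and (3) gives $[W,R]=s-2PW$.

Suppose that W and R preserve a subspace $0\ne E'\ne E$. The operator PW has rank at most one, so it vanishes on E′ or on E/E′. On that space a commutator equals $s\cdot1$, which is impossible by taking traces. So the pair (W,R) is irreducible.

The trace of (3) gives $\omega(a,Wa)=ns$, so Wa ≠ 0. An element of G fixing (W,V,a) is therefore a scalar fixing a ≠ 0. Thus G acts freely.

Let $\zeta\in\mathfrak p$ be trace-orthogonal to the image of dμ.

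- Varying V gives $[\zeta,W]=0$, since this commutator lies in $\mathfrak p$.
- Varying W gives $R\zeta=\zeta R^*$, since the difference lies in $\mathfrak g$.
- Varying a then gives $4\omega(\dot a,\zeta Wa)=0$ for all $\dot a$, so $\zeta Wa=0$.

By the first two identities, W and R preserve the image of ζ. By the third, ζ is not invertible. Hence ζ = 0.

So the fibre of μ is smooth of dimension dim G + 2n. Its quotient by the free action is smooth by Luna's slice theorem. ∎

Let A be the invariant ring of the scheme (3), with s variable, modulo its s-torsion. It is graded by deg W = deg V = 2, deg a = 1 and deg s = 4. Put $p_{ij}=\frac12\mathrm{tr}\,W^{2i}V^j$.

**Lemma 2.2.** *The assignment $\sum_k u_k^iv_k^j\mapsto p_{ij}$ defines an isomorphism $\mathcal O(\mathrm{Sym}^n\mathbb C^2)\cong A/sA$.*

*Proof.* Work in the coordinate ring of the scheme $\mu^{-1}(0)$. By the first fundamental theorem [Pr], its invariants are generated by $\mathrm{tr}\,w$ and $\langle w\rangle=\omega(a,wa)$, where w runs over words in W and V.

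We show that ⟨w⟩ = 0 by induction on the length, adapting the usual argument for $GL_n$ [Na]. We have $\langle w_1Pw_2\rangle=\langle w_1\rangle\langle w_2\rangle$. So, by (3) and induction, we may reorder w as $W^iV^j$. If i = 0, then ⟨w⟩ = 0 because $V^j$ is self-adjoint. If i > 0, then
$$0=\mathrm{tr}\big(W^{i-1}[W,V^{j+1}]\big)=-2(j+1)\langle W^iV^j\rangle .$$

It follows that tr w does not depend on the order of the letters. Taking adjoints shows that it vanishes when W occurs an odd number of times. So the $p_{ij}$ generate the invariants.

The ring $\mathcal O(\mathrm{Sym}^n\mathbb C^2)$ has the following presentation [Do]. Its generators τ(g) depend linearly on $g\in\mathbb C[u,v]$, with τ(1) = n. Its relations say that the (n+1)-st elementary symmetric function, computed from the power sums $\tau(g),\tau(g^2),\dots$, vanishes for every g.

These relations hold for $\tau(u^iv^j)=p_{ij}$. Indeed, lift g to a self-adjoint polynomial $\hat g$ in $W^2$ and V. Then $\tau(g^k)=\frac12\mathrm{tr}\,\hat g^k$. The characteristic polynomial of $\hat g$ is the square of a Pfaffian of degree n, which gives the relation. (Compare [CN].)

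We obtain a surjection $\mathcal O(\mathrm{Sym}^n\mathbb C^2)\to A/sA$. By Lemma 2.1 and (4), the graded ring A has dimension 2n + 1. So A/sA has dimension at least 2n. The source is a domain of dimension 2n, so the surjection is an isomorphism. ∎

In particular, A is a domain. The involution $(W,s)\mapsto(-W,-s)$ is trivial on A/sA. As before, Spec A is pulled back from a flat family $\mathcal B_n$, now with parameter $t=-16s^2$.

**Lemma 2.3.** *The families $\mathcal C_n$ and $\mathcal B_n$ are f-deformations for the first and second normal forms in (2), respectively.*

*Proof.* By Proposition 1.1, it suffices to compute at a general point of D. The solutions (4) are dense in Spec A, by dimension. On them, $P_{ij}P_{ji}=s^2/4w_iw_j$ gives
$$p_{k0}=\sum u_i^k,\qquad p_{k1}=\sum u_i^kv_i,\qquad p_{02}=\sum v_i^2-4s^2\sum_{i<j}\frac{u_i+u_j}{(u_i-u_j)^2}.$$

Work near a general point of the diagonal $(u_1,v_1)=(u_2,v_2)$. The quantities $x_1$, $x_2$, $u_1+u_2$, $v_1+v_2$, and $u_j,v_j$ for j ≥ 3, are holomorphic functions of the $p_{k0}$ and $p_{k1}$. Lift $x_3$ to the family as
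$$x_3=2p_{02}-(v_1+v_2)^2-2\sum_{j\ge3}v_j^2 .$$
Then
$$x_1x_3-x_2^2=-8s^2(u_1+u_2+x_1g)$$
with g holomorphic. By (1), the class of $\mathcal B_n$ is $u(\partial_u\wedge\partial_v)^2$.

For $\mathcal C_n$, diagonalizing U gives $\mathrm{tr}\,V^2=\sum v_i^2-2s^2\sum_{i<j}(u_i-u_j)^{-2}$. The same computation gives $x_1x_3-x_2^2=-4s^2(1+x_1g)$. ∎

Combining this lemma with Proposition 1.2 gives the local structure.

**Theorem 2.4.** *Near $y=\sum n_ip_i$, with the $p_i$ distinct, every f-deformation is isomorphic to a fibre product over Δ. The i-th factor is $\mathcal C_{n_i}$ if $p_i\notin\Gamma$, and $\mathcal B_{n_i}$ if $p_i\in\Gamma$. In particular, its fibres over t ≠ 0 are smooth near y.*

### 2.3. Proof of Theorem A

Let S be del Pezzo. By Proposition 1.1 and the Künneth formula,
$$H^i(Y,\Theta_Y)=H^i(S,\Theta_S),\qquad H^i(Y,\mathcal T^1)=H^i(S,K_S^{-2}).$$
The groups $H^2(S,\Theta_S)$ and $H^1(S,K_S^{-2})$ vanish, and $\mathcal T^2=0$. The local-to-global spectral sequence gives the exact sequence of the theorem and the vanishing of the obstruction space $\mathbb T^2(Y)$.

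So the Kuranishi space is smooth, and f-deformations exist. Their nearby fibres are smooth by Theorem 2.4 and compactness. They lie in one family, because the complement of a proper analytic subset of a ball is connected.

A line bundle L on S induces a line bundle $L^{(n)}$ on Y, with
$$(L^{(n)})^{2n}=(2n-1)!!\,(L^2)^n,\qquad \chi(L^{(n)})=\tbinom{\chi(L)+n-1}{n}.$$
Since $\omega_Y=K_S^{(n)}$, the nearby fibres are Fano, with the stated degree and $h^0(-K)$. The Picard number will follow from Theorem B.

Suppose that the general $X_t$ had a nonzero vector field. Then there would be a relative vector field on $\mathcal X$ not divisible by t. It would restrict to a nonzero $\xi\in H^0(S,\Theta_S)$ with $L_\xi f=0$. This ξ would lift to the K3 surface $\widetilde S$, which is impossible.

Finally, the moduli stack of Gorenstein Fano varieties is smooth at Y, of dimension
$$-\chi(\Theta_S)+h^0(K_S^{-2})=(10-2d)+(3d+1)=d+11 .$$
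It has the same dimension at $X_t$. Hence $h^1(\Theta_{X_t})=d+11$. ∎

## 3. Cohomology

Let o(n) be the number of partitions of n into odd parts. By Euler's theorem, it is also the number of partitions into distinct parts.

**Lemma 3.1.** *The Euler characteristic of $B_n$ is at least o(n).*

*Proof.* Let $\mathbb C^*$ act on $B_n$ by $(W,V,a)\mapsto(c^2W,c^{-2}V,c^{-1}a)$. The map $(p_{k0},p_{0k})_{1\le k\le n}:B_n\to\mathbb C^{2n}$ is finite, by Lemma 2.2 and the graded Nakayama lemma. Its coordinates have nonzero weights. So the fixed set is finite, and its cardinality is $\chi(B_n)$.

Let λ be a partition of n into distinct parts. Write E as an orthogonal sum of irreducible $\mathfrak{sl}_2$-modules $E_i$ of dimensions $2\lambda_i$, and let W be the raising operator. Take $a=\sum a_i$, with $a_i\in E_i$ of weight −1 and $\omega(a_i,Wa_i)=\lambda_is$.

The element $s-WP-PW\in\mathfrak p$ has weight zero. It is trace-orthogonal to the projectors onto the $E_i$, which span the $\mathfrak{sl}_2$-invariants of End E. So it equals [W,V] for some $V\in\mathfrak p$ of weight −2.

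This solves (3). The resulting point is fixed, because the torus of $SL_2\subset G$ realizes the action on it. Different λ give different Jordan types of W. ∎

Let $\mathcal X\to\Delta$ be an f-deformation, either as in Theorem A or equal to $\mathcal B_n$. Let Ψ be its complex of nearby cycles on Y, with rational coefficients. Then Ψ[2n] is perverse. The local models are positively graded, so the stalk of Ψ at $\sum n_ip_i$ is the cohomology of the corresponding product of the spaces $C_{n_i}$ and $B_{n_i}$.

Let $\mathcal E$ be the anti-invariant part of the pushforward of $\mathbb Q_{\widetilde S}$ to S. It has rank one off Γ and is zero on Γ. Put $\mathcal E_k=\mathbb Q_S$ for odd k and $\mathcal E_k=\mathcal E$ for even k.

For a partition $\lambda=(\lambda_1,\dots,\lambda_\ell)$ of n, push forward $\boxtimes_i\mathcal E_{\lambda_i}$ along
$$S^\ell\to Y,\qquad (p_i)\mapsto\sum\lambda_ip_i .$$
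Let $\mathcal P_\lambda$ be the part invariant under permutations of equal parts. It is a direct summand of a finite pushforward of the constant sheaf on the manifold $\widetilde S^\ell$. Therefore $\mathcal P_\lambda[2\ell]$ is the intersection complex of a rank one local system on a dense open part of the stratum $Y_\lambda$ of cycles of type λ.

**Proposition 3.2.** *We have $\Psi\cong\bigoplus_\lambda\mathcal P_\lambda[-2(n-\ell)]$. The square of the monodromy of Ψ is the identity.*

*Proof. Step 1: the open set $Y^\circ=\mathrm{Sym}^n(S\setminus\Gamma)$.* Here the family locally has a simultaneous resolution after a double cover of Δ. So the square of the monodromy is trivial, and Ψ is locally the direct image of ℚ under the Hilbert–Chow morphism.

By [GS], that direct image, shifted by 2n, is a sum of intersection complexes, one of rank one for each stratum. The decomposition by supports is canonical, so it glues. It remains to identify the local systems $\mathcal H^{2(n-\ell)}\Psi|_{Y_\lambda}$.

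Along the stratum $(2,1^{n-2})$, the total space is smooth and t is a Morse–Bott function. By (1), its normal bundle is $\mathrm{Sym}^2\Theta_S$, and its Hessian is the discriminant divided by f. An orientation of the vanishing cycle is a square root of the determinant of the Hessian, or equivalently a square root of f. Hence $\mathcal H^2\Psi=\nu_*\mathrm{pr}_1^*\mathcal E$ on $Y^\circ$.

At a point $\sum\lambda_ip_i$, the branches of ν therefore identify $H^2(C_{\lambda_i})$ with $\mathcal E_{p_i}$ whenever $\lambda_i\ge2$. The ring $H^*(C_k)$ is the cohomology of the punctual Hilbert scheme, which is irreducible and projective of dimension k − 1. So $H^{2k-2}(C_k)$ is spanned by the (k−1)-st power of a generator of $H^2$.

Cup product now identifies the local system on $Y_\lambda$ with $\boxtimes_i\mathcal E^{\otimes(\lambda_i-1)}$, compatibly with permutations. This proves the proposition on $Y^\circ$.

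*Step 2: there are no other constituents.* Let $\mathcal R$ be the sum of the simple constituents of Ψ[2n] supported outside $Y^\circ$. We compare Euler characteristics of stalks at $\sum n_ip_i$.

For both Ψ and $\bigoplus\mathcal P_\lambda$, this Euler characteristic is a product over i. A point $p_i\notin\Gamma$ contributes the number of partitions of $n_i$ to both. A point $p_i\in\Gamma$ contributes $\chi(B_{n_i})$ to the first and $o(n_i)$ to the second. The difference of the two products is the stalk Euler characteristic of $\mathcal R$.

At a general point of an r-dimensional component of its support, a perverse sheaf has nonzero Euler characteristic, of sign $(-1)^r$.

We prove $\chi(B_n)=o(n)$ by induction, using the family $\mathcal B_n$. The case n = 1 holds because $B_1=\mathbb C^2$. By induction, the stalk Euler characteristic of $\mathcal R$ vanishes off the line $\{np:p\in\Gamma\}$. So $\mathcal R$ is supported on this line. At a general point of the line we get $\chi(B_n)-o(n)\le0$. Lemma 3.1 forces equality.

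For every family under consideration, the stalk Euler characteristics of $\mathcal R$ now vanish everywhere. Thus $\mathcal R=0$, and Ψ[2n] is the intermediate extension of its restriction to $Y^\circ$. Both assertions follow from Step 1. ∎

*Proof of Theorem B.* By [Sa], Ψ[2n] underlies a Hodge module, filtered by the monodromy weight filtration, whose hypercohomology is the limit mixed Hodge structure. The monodromy is finite, so this module is pure of weight 2n.

Its summand indexed by λ is generically a rank one variation of weight 2(n − ℓ), hence of type (n − ℓ, n − ℓ). Finally, $H^*(Y,\mathcal P_\lambda)=\bigotimes_k\mathrm{Sym}^{m_k}H_k$, and N has Hodge numbers (1, 20 − ρ, 1). A pure limit has the same Hodge numbers as $X_t$. ∎

## 4. The projective plane

Now let S = ℙ². Let h be the class of $\mathcal O(1)^{(n)}$. This line bundle extends to $\mathcal X$, because $H^2(\mathcal O_Y)=0$.

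### 4.1. Proof of Theorem C(1)

Theorem B gives $b_2(X)=1$. A line plus n − 1 distinct fixed points off it defines a curve of degree one in the smooth locus of Y. So h is primitive on X. The index and degree follow from §2.3.

The variety $\mathrm{Sym}^2\mathbb P^2\subset\mathbb P^5$ is the determinantal cubic. This settles the case n = 2.

The Peskine variety of a trivector σ on $\mathbb C^{10}$ is $\{F\in\mathbb P^9:\mathrm{rk}\,\sigma(F,\cdot,\cdot)\le6\}$. For general σ it is a smooth Pfaffian subvariety of codimension 3 and degree 15 [BS]. Consider the trivector on $\mathrm{Sym}^3\mathbb C^3$ given by $\sigma_0(a^3,b^3,c^3)=\det(a,b,c)^3$, as in [DHOV]. It satisfies $\sigma_0(F,b^3,c^3)=F(b\times c)$.

For F = xyz, this skew form pairs only monomials whose product is $x^2y^2z^2$. So its rank is at most 6. For $F=x^2z+xy^2$ it equals
$$(xy^2-x^2z)\wedge yz^2+x^2y\wedge z^3+xz^2\wedge y^3-2\,xyz\wedge(y^2z+xz^2),$$
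which has rank 8.

Every plane cubic that is not a union of lines degenerates under $PGL_3$ to this last cubic, a conic with a tangent line. So the Peskine scheme of $\sigma_0$ is supported on $\mathrm{Sym}^3\mathbb P^2\subset\mathbb P^9$.

This scheme has the expected codimension, so it is Cohen–Macaulay and a flat limit of Peskine sixfolds. It is reduced, because $\mathrm{Sym}^3\mathbb P^2$ also has degree 15. Hence Peskine sixfolds smooth Y. ∎

### 4.2. Proof of Theorem C(2)

Let $\gamma\in H^4(Y,\mathbb Q)$ be the class of $p+\mathrm{Sym}^{n-1}\mathbb P^2$. Its pullback to $(\mathbb P^2)^n$ is $\sum_i\mathrm{pr}_i^*[\mathrm{pt}]$. Theorem B gives
$$H^4_{\lim}=\langle h^2,\gamma\rangle\oplus N(-1)\oplus\mathbb Q\varepsilon .\tag{5}$$
The three terms come from the partitions $(1^n)$, $(2,1^{n-2})$ and $(3,1^{n-3})$. We normalize ε to have degree one on the punctual Hilbert scheme $\Pi_3$ of length three. For n = 2 we put ε = 0. Set m = 3(n − 2).

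*The form q.* The summands in Proposition 3.2 have distinct supports, so they are orthogonal for Poincaré duality. On each summand the pairing is a scalar multiple of the natural one. The scalar can be computed at a general point of the stratum, hence on the Hilbert scheme.

The punctual Hilbert scheme of length k has self-intersection $(-1)^{k-1}k$ in the transversal slice [ES]. The scalars for the last two terms of (5) are therefore −1/2 and 1/3. Integrating over Y, D and $\mathbb P^2\times\mathrm{Sym}^{n-3}\mathbb P^2$ gives
$$q(h^2,h^2)=(2n-1)(2n-3),\qquad q(h^2,\gamma)=2n-3,\qquad q(\gamma,\gamma)=1,$$
$$q|_N=-\tfrac14(\ ,\ )_{\widetilde S},\qquad q(\varepsilon,\varepsilon)=m .$$
The extra factor 1/2 on N comes from the degree of $\widetilde S\to\mathbb P^2$. For the last value, note that h pulls back to $3h_{\mathbb P^2}+h$. Its top power on $\mathbb P^2\times\mathrm{Sym}^{n-3}\mathbb P^2$ is $9(n-2)(2n-5)!!$.

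*The class $c_2$.* We may take f very general, since the isometry class of $H^4_{\rm var}$ is a deformation invariant. We claim that
$$c_2(X)=6h^2+m\gamma-\varepsilon .\tag{6}$$

The component of $c_2$ in N vanishes, because N contains no nonzero Hodge class.

Put $e=(h^2-\gamma)/2$. On $(\mathbb P^2)^n$, the second Chern class is 3γ + 9e, and the sum of the diagonals is (n − 1)γ + e. Restricting to the smooth locus of Y shows that the first component of $c_2(X)$ is
$$3\gamma+9e+\theta\big((n-1)\gamma+e\big)$$
for some θ ∈ ℚ. Comparing $\chi(kh)=\binom{(k+1)(k+2)/2+n-1}{n}$ with Riemann–Roch gives
$$(2c_2-9h^2)\,h^{2n-2}=(12n-15)(2n-3)!! .$$
This forces θ = 3, which gives the component $6h^2+m\gamma$.

By the simultaneous resolution, the coefficient of ε is $\int_{\Pi_3}c_2(\mathrm{Hilb}^3\mathbb C^2)$. The tangent bundle has K-class $\mathcal V+\mathcal V^\vee$, where $\mathcal V$ is the tautological bundle [Na].

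The surface $\Pi_3$ is the cone over a twisted cubic. It is resolved by the Hirzebruch surface $\mathbb F_3$, with fibre φ and negative section σ. There $\mathcal V$ has a filtration by line bundles of classes 0, φ and 2φ + σ. So the coefficient is $2c_2(\mathcal V)-c_1(\mathcal V)^2=2-3=-1$. This proves (6).

*Conclusion.* Suppose n ≥ 3. The Gram determinant of $(h^2,\gamma,\varepsilon)$ is 2(2n − 3)m. By (6), that of $(h^2,c_2)$ is
$$(2n-1)(2n-3)(m^2+m)-m^2(2n-3)^2=(2n-3)\,m\,(8n-13).$$
Hence $H^4_{\rm var}$ is the orthogonal sum of N(−1) and a line of type (2,2). Modulo squares, the discriminant of this line is 2(8n − 13).

For n = 2, the discriminant of the line is 2/3, which is again 2(8n − 13) modulo squares. Since $N\cong(U^2\oplus E_8(-1)^2\oplus\langle-2\rangle)\otimes\mathbb Q$, statement (2) follows. ∎

### 4.3. The twentieth period

Double planes account for 19 periods. The next lemma supplies the last one. Let $\pi:\mathcal X\to\Delta$ be an f-deformation.

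**Lemma 4.1.** *For small t ≠ 0, the class $\gamma\in H^4(X_t,\mathbb Q)$ is not of type (2,2).*

*Proof.* Define $r:\Omega_Y^{[2]}\to\nu_*K$ by evaluating an invariant 2-form, along the diagonal $p_1=p_2$, on vectors of the form (a,−a,0,…,0).

Invariant 1-forms vanish on such vectors. So $r\circ d:\Omega_Y^{[1]}\to\nu_*K$ is $\mathcal O_Y$-linear. It sends $\sum\mathrm{pr}_i^*\eta$ to 2dη, so it is surjective by (∗). Let $\mathcal K$ be its kernel:
$$0\to\mathcal K\to\Omega_Y^{[1]}\to\nu_*K\to0 .\tag{7}$$
Since $H^2(\Omega_Y^{[1]})=H^3(\Omega_Y^{[1]})=0$, we get $H^3(Y,\mathcal K)\cong H^2(D,K)=\mathbb C$.

Let $\mathcal F$ be the reflexive hull of $\Omega^1_{\mathcal X/\Delta}$. We claim that $\mathcal F/t\mathcal F=\mathcal K$.

Outside $Z_1$, the sheaf $\Omega^1_{\mathcal X/\Delta}$ has projective dimension at most one and is locally free in codimension two. So it is already reflexive there. For $\mathbb C^2/\pm1$, the Kähler differentials inject into the invariant 1-forms, with cokernel spanned by u dv − v du. This proves the claim outside $Z_1$.

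At a point of $Z_1$, work on the spectrum of the local ring of $\mathcal X$. Let j be the inclusion of the complement of $Z_1$. By (7), $\mathcal K$ has depth at least three along $Z_1$. So there is an exact sequence
$$\mathcal F\xrightarrow{t}\mathcal F\to\mathcal K\to R^1j_*j^*\mathcal F\xrightarrow{t}R^1j_*j^*\mathcal F\to0 .$$
The sheaf $\mathcal F$ is reflexive, and $Z_1$ has codimension five in $\mathcal X$. Hence $R^1j_*j^*\mathcal F$ is finitely generated, by Grothendieck's finiteness theorem [SGA2, Exp. VIII]. It vanishes by Nakayama's lemma. The claim follows.

The coherent sheaf $R^3\pi_*\mathcal F$ has generic rank $h^{1,3}=1$. Its fibre at 0 injects into $H^3(\mathcal K)=\mathbb C$. So it is free of rank one near 0.

The higher direct images of $\mathcal O_{\mathcal X}$ vanish. Hence the map of complexes $\mathbb C\to[\mathcal O_{\mathcal X}\to\mathcal F]$ sends γ to a section of $R^3\pi_*\mathcal F$. Its value at t ≠ 0 is the (1,3)-component of γ. It suffices to show that its image in $H^3(\mathcal K)$ is nonzero.

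By (7), the complex $[\mathcal O_Y\to\mathcal K]$ is quasi-isomorphic to $[\mathcal O_Y\to\Omega_Y^{[1]}\to\nu_*K]$. The invariant de Rham complex $\Omega_Y^{[\bullet]}$ resolves $\mathbb C_Y$, and it maps to this last complex by (id, id, r).

On Y, the class $\gamma=\sum\mathrm{pr}_i^*[\mathrm{pt}]$ has type (2,2). So its image is $r(\gamma)\in H^2(D,K)$. The terms i = 1, 2 each contribute [pt], and the other terms contribute zero. The image is therefore 2[pt] ≠ 0. ∎

### 4.4. Proof of Theorem C(3) and C(4)

Identify the Kuranishi space of Y with a neighbourhood of 0 in its tangent space $H^0(\mathcal O_{\mathbb P^2}(6))$. Pull the Kuranishi family back by $(f,s)\mapsto s^2f$. Here s lies in a small disc, and f lies in a small ball around a general sextic.

The locus of singular fibres is closed analytic. By Theorem A, its components other than s = 0 meet s = 0 in a proper analytic subset, which we avoid. So the fibres are smooth for s ≠ 0.

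By Proposition 3.2, the monodromy around s = 0 is trivial. The period map ℘ of $H^4_{\rm var}$ therefore extends holomorphically across s = 0, where its value is the limit Hodge structure.

This limit is $N(-1)\oplus\mathbb Q(-2)$. By the Torelli theorem, a given rational Hodge structure arises in this way from only countably many double planes. So $\wp|_{s=0}$ has generic rank at least 19. Choose local functions $g_1,\dots,g_{19}$ on the period domain whose pullbacks have independent differentials on s = 0.

Put $g_{20}=q(\alpha,\gamma)$, where α is a local generator of $H^{3,1}$ on the period domain. The pullback of $g_{20}$ vanishes on s = 0. By Lemma 4.1 it does not vanish identically. So near a general point of s = 0 it is a unit times a positive power of s.

It follows that $\wp^*(dg_1\wedge\dots\wedge dg_{20})\ne0$. Thus the period map has rank 20 at a general X. Since $h^1(\Theta_X)=20$, this proves (3).

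For (4), note that 8n − 13 ≡ 3 (mod 4). So polarized fourfolds of $K3^{[2]}$ type with square 2(8n − 13) and divisibility 2 exist. Their periods fill the complement of a countable union of hyperplane sections of the period domain [DM].

Their second cohomology is $U^3\oplus E_8(-1)^2\oplus\langle-2\rangle$. By Witt's theorem, the rational primitive part is isometric to the quadratic space in (2). By (3), the period of a very general X avoids the excluded hyperplanes. ∎
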